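\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand\eps{\varepsilon}
\newcommand\Prb{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Qb{\overline{\mathbb{Q}}}
\newcommand\Ent{\mathbf{H}}
\DeclareMathOperator{\hgt}{ht}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{defn}{Definition}
\newtheorem{question}{Question}

\title{Distinct Subtended Angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How many points can be placed in the plane if they are to realise only
$n$ distinct angles? We show that, apart from the points on one line or
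circle, there can be only $n^{1/2+o(1)}$. More precisely, if every line
and every circle misses at least $m$ points of a finite set, then some
point of the set is the apex of at least $m^2e^{-C\sqrt{\log m}}$
distinct angles.

The exponent $2$ is best possible. In particular, the least number of
angles realised by $m$ points in general position is $m^{2-o(1)}$. The
best previous lower bound was $m^{1+c}$ for a small constant $c>0$.
\end{abstract}

\maketitle

\section{Introduction}
Balister, Bollob\'as, F\"uredi, Leader and Walters~\cite{BBFLW} studied
how few points suffice to realise $n$ given angles. Our question is the
opposite one. How many points can be placed in the plane without
realising more than $n$ angles? Equivalently, how few distinct angles
can $m$ points realise? (A set realises an angle in $(0,\pi)$ with
\emph{apex} $p$ if the angle equals $q\widehat pr$, where $p$, $q$ and
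$r$ are points of the set.)

It is easy to get down from the obvious $O(m^3)$ angles to $O(m^2)$. For
example, the lines through pairs of the points $(i,i^2)$, $1\le i\le m$,
have fewer than $2m$ slopes. There are also two ways of doing much
better. The regular $m$-gon realises $m-2$ angles, and a suitable set of
$m-1$ points on a line, with one further point, realises $O(m)$.
Konyagin, Passant and Rudnev~\cite{KPR} asked whether constructions on a
line or a circle are the only way to realise fewer than $m^{2-\eps}$
angles. Our main result shows that a set with so few angles does lie on
a line or circle, apart from a polynomially small fraction of its points.

\begin{theorem}\label{t:main}
  There is a constant $C$ with the following property. Suppose that $P$
  is a finite set in the plane, and that every line and every circle
  misses at least $m\ge1$ points of $P$. Then some point of $P$ is the
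  apex of at least
  \[
  m^2e^{-C\sqrt{\log m}}
  \]
  distinct angles realised by $P$.
\end{theorem}

Thus, if $P$ realises only $n$ angles, then all but $n^{1/2+o(1)}$ of its
points lie on one line or circle. The points on the parabola show that
the exponent is best possible. They are in \emph{general position},
meaning that no three are on a line and no four on a circle. So we also
obtain the correct exponent for such sets, and we obtain it at almost
every apex.

\begin{corollary}\label{c:general}
  The least number of distinct angles realised by $m$ points in general
  position in the plane is $m^{2-o(1)}$. Moreover, for fixed $0<\eps<1$,
  all but at most $m^{1-\eps/2+o(1)}$ points of any such set are each the
  apex of at least $m^{2-\eps}$ distinct angles.
\end{corollary}

(For the second statement, apply Theorem~\ref{t:main} to the set of
exceptional points.) One might hope to replace the bound in
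Theorem~\ref{t:main} by a constant multiple of $m^2$, but a simple
example rules this out.

\begin{proposition}\label{p:grid}
  The square grid with $m$ points realises $o(m^2)$ distinct angles.
\end{proposition}

The grid also suggests the proof of Theorem~\ref{t:main}. There an angle
is the argument of a product of two Gaussian integers, and there are many
angles because a product nearly determines its factors: we need only say
which primes belong to which factor. We imitate this for an arbitrary
set, working in a number field that contains its coordinates. We have no
control over this field, and it may supply no useful primes. The main
step is a determinant argument showing that, in that case, the set is so
evenly distributed that a typical angle cannot be repeated often at a
given apex.

In Section~\ref{s:heights} we choose suitable coordinates. We treat the
case of few useful primes in Section~\ref{s:rigid}, and the case of many
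in Section~\ref{s:branch}. These are combined in Section~\ref{s:lower} to
prove Theorem~\ref{t:main}. Section~\ref{s:upper} contains the proof of
Proposition~\ref{p:grid}, and the last section lists some problems that
remain.

\bigskip
The problem has some history. It is the analogue for angles of the
distinct distances problem of Erd\H{o}s, for which the correct exponent
was found by Guth and Katz~\cite{GK}. Corr\'adi, Erd\H{o}s and Hajnal
(see~\cite[p.~846]{EP}) asked whether $m$ points, not all on a line,
always determine at least $m-2$ angles, and a linear bound follows from
Beck's theorem~\cite{Beck}. Fleischmann, Konyagin, Miller, Palsson,
Pesikoff and Wolf~\cite{FKMPPW} found sets in general position with
$O(m^2)$ angles; the parabola example is from~\cite{KPR}. Ascoli et
al.~\cite{Ascoli} conjectured that $m^2$ is the true order.
Corollary~\ref{c:general} proves this up to a factor $m^{o(1)}$.

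Superlinear lower bounds are recent. Konyagin, Passant and
Rudnev~\cite{KPR} obtained $\Omega(m^{5/4})$ for sets in convex position
not lying on a circle. Roche-Newton~\cite{RN} obtained
$\Omega(m^{29/28})$ for Cartesian squares, where Theorem~\ref{t:main}
gives $m^{2-o(1)}$. Very recently Bhowmick, Roche-Newton and
Warren~\cite{BRW} proved a bound of $m^{1+c}$, for a small $c>0$, for all
sets except those lying on a line or circle up to at most two special
points. They deduced a positive answer to the question of Corr\'adi,
Erd\H{o}s and Hajnal for large $m$.

We borrow several ideas. As in~\cite{BRW}, we encode directions by
complex numbers, and in Lemma~\ref{l:seven} we use the relations between
the directions from several fixed points. The plan of studying a planar
metric problem through the product formula, with random grids at the
archimedean places, comes from OpenAI's work on pinned
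distances~\cite{OAI}, although we use no result from that paper. The
matrix in Section~\ref{s:rigid} is Loewner's~\cite{Loewner}. Its
connection with rational interpolation is classical, and low rank
approximations to such matrices are well known (see~\cite{BT}). The count
in Lemma~\ref{l:circular} is in the spirit of Sz\'ekely~\cite{Szekely}.

\section{Heights and drawings}\label{s:heights}

In Sections~\ref{s:heights}--\ref{s:lower} the word \emph{circle}
includes straight lines. We identify the plane with $\C$, so four points
lie on a circle exactly when their cross ratio is real. For distinct
points put
\[
\sigma(p,q)=\sigma(q,p)=\frac{p-q}{\bar p-\bar q}.
\]
This records the direction of the line $pq$, and
$\sigma(p,q)/\sigma(p,r)=\exp(\pm2i\,q\widehat pr)$.

Whether given points coincide, lie on a circle, or form equal angles is
expressed by polynomial equations and inequalities with integer
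coefficients. Hence, by Tarski's theorem on real closed fields, we may
assume that the points of $P$ are algebraic.

We recall some facts about heights (see~\cite[Chapter 1]{BG}). For a
place $v$ of a number field $K$, let $|\cdot|_v$ extend the usual real or
$p$-adic absolute value, and let $\lambda_v=[K_v:\Q_v]/[K:\Q]$. The
weights $\lambda_v$ of the archimedean places sum to $1$, and the product
formula says that $\sum_v\lambda_v\log|x|_v=0$ for $x\in K^*$. For a real
function $f$ on the places put $\|f\|=\sum_v\lambda_v|f(v)|$, and write
$\log|x|$ for the function $v\mapsto\log|x|_v$. The height of $x\in K^*$
is $\hgt(x)=\frac12\|\log|x|\|$, and $\hgt(0)=0$. It does not depend on
$K$, and
\[
d(x,y)=\hgt(x/y)
\]
is a pseudometric on $\Qb^*$, invariant under multiplication. Also
$\hgt(x\pm y)\le\hgt(x)+\hgt(y)+\log2$. Thus boundedly many arithmetic
operations on numbers of height at most $h$ give a number of height
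$O(h+1)$.

We need the following theorem of Bombieri and Zannier~\cite{BZ} (see
also~\cite[Section 4.2]{BG}).

\begin{theorem}\label{t:BZ}
  For all $s$ and $D$ there are $\gamma>0$ and $N_0$ with the following
  property. If $X\subset(\Qb^*)^s$ is defined by polynomials over $\Qb$
  of degree at most $D$, then at most $N_0$ points of $X$ have all
  coordinates of height at most $\gamma$ and lie in no translate of a
  positive-dimensional subtorus contained in $X$.
\end{theorem}

\begin{lemma}\label{l:seven}
  There are absolute constants $\gamma>0$ and $N_0$ such that the
  following holds for all distinct $p_1,\dots,p_7\in P$ and all
  $\sigma_0\in\Qb^*$. At most $N_0$ points $q\in P$ lie on no circle
  through three of the $p_i$ and satisfy
  $d(\sigma(p_i,q),\sigma_0)\le\gamma$ for every $i$.
\end{lemma}
\begin{proof}
  Let $X$ be the set of $x\in(\Qb^*)^7$ for which the matrix with rows
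  $(1,\ \sigma_0x_i,\ p_i-\sigma_0x_i\bar p_i)$ has rank at most two. A
  point $q$ as in the lemma gives a point $x\in X$ with
  $x_i=\sigma(p_i,q)/\sigma_0$. The $x_i$ are not all equal, and so they
  determine $q$. By Theorem~\ref{t:BZ} it is enough to show that there
  are no integers $a_i$, not all zero, with $(x_it^{a_i})_i\in X$ for all
  $t\ne0$.

  Suppose that there are. Expressing the third column in terms of the
  first two gives rational functions $Z$ and $W$ with $Z(1)=q$,
  $W(1)=\bar q$ and
  \[
  Z(t)-p_i=\sigma_0x_it^{a_i}(W(t)-\bar p_i)\qquad(1\le i\le7).
  \]
  If $W$ were constant then $Z(t)=p_i+(q-p_i)t^{a_i}$ for every $i$,
  which is impossible as the $p_i$ are distinct. Similarly $Z$ is not
  constant. At least three indices, say $1$, $2$ and $3$, satisfy
  $p_i\notin\{Z(0),Z(\infty)\}$ and $\bar p_i\notin\{W(0),W(\infty)\}$.
  For these, $Z-p_i$ and $W-\bar p_i$ have the same zeros on the Riemann
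  sphere, with multiplicity. Hence $(Z-p_1)/(Z-p_2)$ is a constant
  multiple of $(W-\bar p_1)/(W-\bar p_2)$. Evaluating at $t=1$ and at a
  zero of $Z-p_3$, we find that the cross ratio of $p_1,p_2,p_3,q$ is
  real, a contradiction.
\end{proof}

By a \emph{pair} $(A,B)$ we mean two disjoint non-empty subsets of $P$,
called its sides. A \emph{subpair} $(A',B')$ has $A'\subset A$ and
$B'\subset B$. It has \emph{density} $\beta$ if $|A'|\ge\beta|A|$ and
$|B'|\ge\beta|B|$. Let $\theta>0$ be a small constant, to be fixed in the
next section. Call $(A,B)$ \emph{transversal} if every circle meeting
both sides contains at most $\theta|A|$ points of $A$ and at most
$\theta|B|$ points of $B$. Note that this forces $|A|,|B|\ge1/\theta$.

We shall use only the directions from $A$ to $B$. These need not
determine the shape of the configuration, and may have much smaller
height than its coordinates. So we allow ourselves to move the points.

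\begin{defn}
  A \emph{drawing} of $(A,B)$ consists of $\sigma_0\in\Qb^*$ and
  injective maps $z,w\colon A\cup B\to\Qb$ such that
  \begin{equation}\label{e:draw}
    \sigma_0(z_p-z_q)=\sigma(p,q)(w_p-w_q)\qquad(p\in A,\ q\in B),
  \end{equation}
  and such that any four points of $A\cup B$ not on a circle have
  different cross ratios under $z$ and under $w$. We write
  $H(x)=1+\hgt(z_x)+\hgt(w_x)$.
\end{defn}

For example, $\sigma_0=1$, $z_x=x$, $w_x=\bar x$ is a drawing. The next
lemma finds a drawing whose heights are no larger, up to a constant
factor, than the spread of the directions.

\begin{lemma}\label{l:draw}
  There is an absolute constant $c_1>0$ such that the following holds for
  all sufficiently small $\theta$. Let $(A,B)$ be transversal. Then,
  after interchanging $A$ and $B$ if necessary, there are a subpair
  $(A_0,B_0)$ of density $1/4$, a set $A_1\subset A$ with
  $|A_1|\ge c_1|A|$, a drawing of $(A_0\cup A_1,B_0)$ and a number $h\ge1$
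  such that
  \begin{enumerate}
  \item[(i)] $H(x)\le h$ for all $x\in A_0\cup B_0$;
  \item[(ii)] for all $p\in A_1$ and $\tau\in\Qb^*$, at least $c_1|B_0|$
    points $q\in B_0$ satisfy $d(\sigma(p,q),\tau)>c_1\max(h,H(p))$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  For fixed $\sigma_0$ the solutions $(z,w)$ of~\eqref{e:draw} form a
  vector space. Its dimension does not depend on $\sigma_0$, and we call
  it the dimension of the pair. It is at least three, since we may
  translate and scale a drawing. If $y$ and $y'$ are on the opposite side
  to $x$ and are not collinear with $x$, then~\eqref{e:draw} determines
  $(z_x,w_x)$ from the values at $y$ and $y'$. So, in any subpair of
  density $1/2$, the values at two points $p_1,p_2$ of the first side
  determine those at the points of the second side off the line $p_1p_2$.
  By transversality they then determine those on the whole first side,
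  and then all the rest. Thus such a subpair has dimension three or four.

  If some subpair of density $1/2$ has dimension four, replace $(A,B)$ by
  it. This at most doubles $\theta$. Now either $(A,B)$ has dimension
  four, or all its subpairs of density $1/2$ have dimension three.

  Let $h_*\ge1$ be the infimum of the numbers $h$ for which some drawing
  of $(A,B)$ has $H\le h$ on a subpair of density $1/2$. Fix a drawing
  and a subpair for which this holds with $h=2h_*$. Let $\Lambda$ be a
  large absolute constant; $c_1$ will be small in terms of $\Lambda$.

  Suppose first that more than a quarter of the points of one side, say
  $A$, have $H(p)>\Lambda h_*$. Let $A_1$ be the set of these points, let
  $(A_0,B_0)$ be our subpair, and let $h=2h_*$. If (ii) fails for $p$ and
  $\tau$, then by transversality there are $q_1,q_2,q_3\in B_0$, not on a
  circle with $p$, such that $d(\sigma(p,q_j),\tau)\le c_1H(p)$. Put
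  $a_j=\sigma(p,q_j)/\sigma(p,q_1)$, $\xi=1/(z_p-z_{q_1})$ and
  $\eta=1/(w_p-w_{q_1})$. Then
  \[
  1+(z_{q_1}-z_{q_j})\xi=a_j\big(1+(w_{q_1}-w_{q_j})\eta\big)\qquad(j=2,3).
  \]
  The determinant of this linear system in $\xi,\eta$ vanishes only if
  $p,q_1,q_2,q_3$ have equal cross ratios under $z$ and $w$. So we can
  solve it, and obtain $H(p)=O(c_1H(p)+h_*)$. This is a contradiction for
  $\Lambda$ large and $c_1$ small.

  Otherwise let $h=\Lambda h_*$, and let $(A_0,B_0)$ consist of all
  points with $H\le h$; it has density $3/4$. Call $p\in A_0$
  \emph{focused} if there is $\tau_p$ with
  $d(\sigma(p,q),\tau_p)\le c_1h$ for all but at most $c_1|B_0|$ points
  $q\in B_0$, and define focused points of $B_0$ in the same way. If a
  proportion $3c_1$ of $A_0$ or of $B_0$ is not focused, then these
  points serve as $A_1$. We assume not, and contradict the definition of
  $h_*$.

  Join $p\in A_0$ to $q\in B_0$ if both are focused and $\sigma(p,q)$ is
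  within $c_1h$ of both $\tau_p$ and $\tau_q$. At most $8c_1|A_0||B_0|$
  edges are missing. So the set $A'$ of points joined to at least
  $0.99|B_0|$ points of $B_0$ has size at least $0.9|A_0|$. Fix distinct
  $p_1,p_2\in A'$, and now put $\sigma_0=\tau_{p_1}$ and $g=5c_1h$. Any
  two points of $A'$ have a common neighbour, so every edge $pq$ with
  $p\in A'$ satisfies $d(\sigma(p,q),\sigma_0)\le g$. Seven points of
  $A'$ have at least $0.93|B_0|$ common neighbours, of which at most
  $70\theta|B|$ lie on circles through three of them. For small $\theta$,
  Lemma~\ref{l:seven} therefore gives $g>\gamma$. Hence $g+1=O(g)$.

  Let $B'$ be the set of common neighbours of $p_1$ and $p_2$ off the
  line $p_1p_2$, so that $|B'|\ge0.97|B_0|$. For $u\in\Qb^2$ define
  $(z^u,w^u)$ on $A'\cup B'$ as follows. It is $0$ at $p_1$ and $u$ at
  $p_2$. At $q\in B'$ it is given by~\eqref{e:draw} for the edges $p_1q$
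  and $p_2q$. At any other $p\in A'$ it is given by~\eqref{e:draw} for
  two fixed non-collinear edges from $p$ to $B'$. All these values are
  linear forms in $u$ whose coefficients have height $O(g)$. Let $U$ be
  the space of those $u$ for which $(z^u,w^u)$ extends to a solution
  of~\eqref{e:draw} on the whole of $(A,B)$. Its dimension is two less
  than that of $(A,B)$, and some $u_0\in U$ gives the drawing
  $z_x=(x-p_1)/\sigma_0$, $w_x=\bar x-\bar p_1$. We claim that some
  $u\in U$ with coordinates of height $O(g)$ gives a drawing.

  Suppose that $\dim U=2$. The conditions for $u$ to give a drawing say
  that finitely many homogeneous polynomials in $u$ do not vanish. They
  hold at $u_0$, and hence at $(1,\zeta)$ for some root of unity $\zeta$.

  Suppose that $\dim U=1$. If equation~\eqref{e:draw} for some edge
  between $A'$ and $B'$ is a non-trivial condition on $u$, then it
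  defines $U$, and a suitable multiple of $u_0$ will do. If not, take
  $u\notin U$ and consider the matrix with entries
  \[
  \sigma_0(z^u_p-z^u_q)(\bar p-\bar q)-(w^u_p-w^u_q)(p-q)
  \qquad(p\in A',\ q\in B').
  \]
  It has rank at most six, and each row has at most $0.01|B_0|$ non-zero
  entries. Choosing rows that span, we see that it has at most
  $0.06|B_0|$ non-zero columns. Deleting these leaves a subpair of
  density $1/2$ and dimension four, which is impossible. This proves the
  claim.

  We now have a drawing of $(A,B)$ with $H=O(g)=O(c_1\Lambda h_*)$ on
  $A'\cup B'$. For small $c_1$ this contradicts the definition of $h_*$.
\end{proof}

We make one choice of the objects in Lemma~\ref{l:draw} for each
transversal pair. There are finitely many pairs, so one number field $K$
contains $P$, its complex conjugate, and all the numbers in these
drawings. From now on all places are places of $K$.

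\section{Rigid pairs}\label{s:rigid}

Let $k$ be an integer, sufficiently large in terms of $\theta$. In this
section the implied constants depend on neither $\theta$ nor $k$. We
begin by saying what we mean by evenly distributed. For $T\ge0$ write
$[x]_T=\max(-T,\min(x,T))$; we apply this to functions place by place.

\begin{defn}
  A finite family $(a_q)$ in $K^*$ is \emph{steady at scale $h$} if
  $\hgt(a_q)\le2h$ for all $q$, and
  \[
  \Big\|\,\E_{q\in F}\big[\log|a_q|\big]_T
  -\E_{q\in F'}\big[\log|a_q|\big]_T\Big\|\le\sqrt\theta\,(h+\|T\|)
  \]
  for all sets $F,F'$ of at least $k^3$ indices and all non-negative
  functions $T$ on the places.
\end{defn}

A steady family remains steady if we pass to a subfamily or increase the
scale. The point of the definition is that the popular ratios formed from
steady families are all close together.

\begin{lemma}\label{l:rich}
  Suppose that $x_q=a_q/b_q$ and $y_r=a'_r/b'_r$, where all four families
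  are steady at scale $h$. Call $\alpha\in K^*$ \emph{$\rho$-rich} if
  $d(x_q/y_r,\alpha)\le\rho h$ for $k^3$ choices of $(q,r)$, no two of
  which have the same $q$ or the same $r$. Then any two $\rho$-rich
  numbers satisfy
  \[
  d(\alpha,\alpha')\le C_0\big(\rho+1/\log(1/\theta)\big)h,
  \]
  where $C_0\ge1$ is an absolute constant.
\end{lemma}
\begin{proof}
  Pick one of the $k^3$ choices of $(q,r)$ for $\alpha$ at random. Let
  $f_1,\dots,f_4$ be $\log|a_q|$, $-\log|b_q|$, $-\log|a'_r|$ and
  $\log|b'_r|$. Put $f=\max_j|f_j|$, $g=\log|\alpha|$ and
  $e=\sum_jf_j-g$, so that $\|e\|\le2\rho h$. Define $f'_j,f',g',e'$ in
  the same way for $\alpha'$. The function $D=\E f+\E f'$ has
  $\|D\|\le32h$, and $|g|\le4D+\E|e|$. Hence at each place, if $T\ge D$,
  \[
  \Big|g-\sum_j\E[f_j]_T\Big|\le\E|e|+(4T+|g|)\Prb(f>T)
  \le2\E|e|+8T\,\Prb(f>T),
  \]
  and similarly for $g'$.

  Let $J=\lfloor\frac14\log_2(1/\theta)\rfloor$. The sum of
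  $T\,\Prb(f>T)+T\,\Prb(f'>T)$ over $T=2D,4D,\dots,2^JD$ is at most $2D$.
  So for one of these $T$ the summand has norm at most $2\|D\|/J$. Using
  steadiness with this $T$ gives
  \[
  \|g-g'\|\le8\rho h+16\|D\|/J+4\sqrt\theta\,(h+\theta^{-1/4}\|D\|).\qedhere
  \]
\end{proof}

Put $\delta=c_1/(2C_0)$. We take $\theta$ to be an absolute constant with
$C_0/\log(1/\theta)\le\delta$, small enough for Lemma~\ref{l:draw} and
for the rest of this section.

\begin{defn}
  A pair $(A,B)$ is \emph{rigid} if there is a set
  $E\subset(A\times B)\cup(B\times A)$ with $|E|\ge|A||B|/k^4$ and the
  following property. Whenever $E_p=\{q:(p,q)\in E\}$ is non-empty, there
  are a \emph{centre} $\sigma_0\in K^*$ and a \emph{scale} $h_p\ge1$ such
  that
  \begin{enumerate}
  \item[(R1)] $\sigma(p,q)=\sigma_0a_q/b_q$ for $q\in E_p$, where $(a_q)$
    and $(b_q)$ are steady at scale~$h_p$;
  \item[(R2)] $d(\sigma(p,q),\sigma(p,q'))>\delta h_p$ for all distinct
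    $q,q'\in E_p$.
  \end{enumerate}
  The pair is \emph{circular} if some circle contains at least
  $\theta|A|$ points of $A$ and at least $\theta|B|$ points of $B$.
\end{defn}

For the rest of this section and the next, fix a pair $(A^*,B^*)$ that is
not circular and has at least $k^2$ points on each side. It has a
transversal subpair of density $\theta/2$. Indeed, if it is not itself
transversal then we may suppose that a circle $C$ contains more than
$\theta|A^*|$ points of $A^*$. Pass to $(A^*\cap C,B^*\setminus C)$. A
circle meeting the second side now contains at most two points of the
first. If some circle $C'$ contains more than a proportion $\theta$ of
the second side, intersect that side with $C'$ and delete $C'$ from the
first side. The resulting pair is transversal.

Let $(A,B)$ be this subpair, and take $A_0$, $A_1$, $B_0$, $h$ and the
drawing from Lemma~\ref{l:draw}. For $x\in K$ let $\langle x\rangle(v)$
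be $\frac12\log(1+|x|_v^2)$ if $v$ is archimedean, and
$\log\max(1,|x|_v)$ otherwise. The chordal metric is given by
\[
\chi_v(x,y)=|x-y|_v\,e^{-\langle x\rangle(v)-\langle y\rangle(v)},\qquad
\chi_v(x,\infty)=e^{-\langle x\rangle(v)}.
\]
It is at most $1$. At an archimedean place it is Euclidean distance on a
sphere in $\R^3$, and at the other places it is an ultrametric. For
distinct $x,y\in A_0\cup B_0$ put
\[
Y_{xy}(v)=-\log\chi_v(z_x,z_y),\qquad Y'_{xy}(v)=-\log\chi_v(w_x,w_y),
\]
and let $\Delta_{xy}=Y_{xy}-Y'_{xy}$. The functions $\langle z_x\rangle$
and $\langle w_x\rangle$ have norm at most $h$. So, by the product
formula, the non-negative functions $Y_{xy}$ and $Y'_{xy}$ have norm at
most $2h$. For $p$ and $q$ on opposite sides,
\begin{equation}\label{e:Delta}
  \log|\sigma_0/\sigma(p,q)|=\Delta_{pq}+\langle w_p\rangle
  +\langle w_q\rangle-\langle z_p\rangle-\langle z_q\rangle.
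\end{equation}

Our two cases are distinguished by the quantity
\[
\mu=\frac1{kh}\,\E\Big\|\max_{s\in S}|\Delta_{sq}|\Big\|,
\]
where $S$ is a uniformly random $k$-subset of $A_0$ and $q$ is an
independent uniformly random point of $B_0$. Roughly speaking, $\mu$ is
large if the $k$ numbers $\sigma(s,q)$ involve different primes. We shall
show that the pair is rigid if $\mu$ is small. First we need some
non-zero determinants.

\begin{lemma}\label{l:rank}
  Suppose that $S$ and $F$ are disjoint finite subsets of $\C$ with
  $|S|=k$ and $|F|\ge2k^2$. Then there is a circle $C$ meeting $F$ such
  that the rows of the matrix
  $(1/\sigma(s,q))_{s\in S\setminus C,\,q\in F}$ are linearly independent.
\end{lemma}
\begin{proof}
  If the rows indexed by $S$ are independent then any circle meeting $F$
  will do. So suppose that $\sum_{s\in S_0}c_s/\sigma(s,q)=0$ for all
  $q\in F$, where $\emptyset\ne S_0\subset S$ and no $c_s$ is zero. The
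  rational function
  \[
  R(\zeta)=\Big(\sum_{s\in S_0}\frac{c_s\bar s}{s-\zeta}\Big)\Big/
  \Big(\sum_{s\in S_0}\frac{c_s}{s-\zeta}\Big)
  \]
  has degree less than $k$. It satisfies $R(\zeta)=\bar\zeta$ on $S_0$,
  and at all but at most $k$ points of $F$. Let $\bar R$ be obtained by
  conjugating the coefficients of $R$. Then $\bar R\circ R$ fixes more
  than $(k-1)^2+1$ points, so it is the identity, and $R$ is a M\"obius
  map. Hence any four solutions of $R(\zeta)=\bar\zeta$ have real cross
  ratio, and all the solutions lie on a circle $C$. This circle contains
  all but at most $k$ points of $F$, so it is the same for every linear
  relation. As $S_0\subset C$, the result follows.
\end{proof}

\begin{lemma}\label{l:steady}
  Suppose that $\mu\le\theta^4$. Then there are $S\subset A_0$ with
  $|S|=k$ and $B_1\subset B_0$ with $|B_1|\ge(1-2\theta)|B_0|$ such that,
  for every $p\in A_1\setminus S$, the families $(z_q-z_p)_{q\in B_1}$
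  and $(w_q-w_p)_{q\in B_1}$ are steady at scale $h_p=\max(h,H(p))$.
\end{lemma}
The idea is that, if a subset of $B_1$ is distributed differently from
$S$ at some place, then a determinant from Lemma~\ref{l:rank} is very
small there. The product formula limits how often this can happen.
\begin{proof}
  Choose $S$ at random. A circle that meets $B$ contains at most
  $4\theta|A_0|$ points of $A_0$. Conditioning on three points of $S$ and
  using Hoeffding's inequality, we see that with probability at least
  $1-k^3e^{-\theta^2k}$ no such circle contains more than $10\theta k$
  points of $S$. So, by two uses of Markov's inequality, we can fix $S$
  with this property such that
  \[
  B_1=\Big\{q\in B_0:\big\|\max_{s\in S}|\Delta_{sq}|\big\|\le\theta^3kh\Big\}
  \]
  has size at least $(1-2\theta)|B_0|$.

  Fix $p\in A_1\setminus S$, and write $x_y=z_y-z_p$ for
  $y\in S\cup B_1$. These numbers are non-zero and have height at most
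  $2h_p$. Call $F'\subset B_1$ a \emph{block} if there is $S'\subset S$
  with $|S'|=|F'|=k'\ge(1-10\theta)k$ for which the matrix
  \[
  M_{sq}=\frac{\sigma_0}{\sigma(s,q)}=\frac{w_s-w_q}{x_s-x_q}
  \qquad(s\in S',\ q\in F')
  \]
  is non-singular. We claim that, for every block and every $T\ge0$,
  \begin{equation}\label{e:block}
    \Big\|\,\E_{q\in F'}\big[\log|x_q|\big]_T
    -\E_{s\in S}\big[\log|x_s|\big]_T\Big\|=O(\theta)(h+\|T\|).
  \end{equation}

  Let $\nu=\lceil\theta k\rceil$ and fix a place $v$. List the numbers
  $\log|x_s|_v$, $s\in S'$, as $a_1\le\dots\le a_{k'}$, and the numbers
  $\log|x_q|_v$, $q\in F'$, as $b_1\le\dots\le b_{k'}$. Let $\ell(v)$ be
  the least $\ell\ge0$ such that
  \begin{equation}\label{e:shift}
    b_{i-3\nu}\le a_i+\ell\quad\text{and}\quad a_{i-3\nu}\le b_i+\ell
    \qquad(3\nu<i\le k').
  \end{equation}
  We show that
  \begin{equation}\label{e:det}
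    |\det M|_v\le C_v\,e^{-\nu^2\ell(v)}
    \max_\pi\prod_{q\in F'}|M_{\pi(q)q}|_v,
  \end{equation}
  where $\pi$ runs over the bijections $F'\to S'$, and $C_v$ is $4^kk!$
  at archimedean places and $1$ elsewhere.

  This is clear if $\ell(v)=0$. Otherwise, by symmetry, we may suppose
  that $\ell(v)=b_{i-3\nu}-a_i$ for some $i$. Then there are $I\subset S'$
  and $J\subset F'$ with $|I|+|J|\ge k'+3\nu$ such that
  $|x_s/x_q|_v\le e^{-\ell(v)}$ on $I\times J$. Write $M=M'+M''$, where
  $M''_{sq}$ is $(x_s/x_q)^\nu M_{sq}$ on $I\times J$ and zero elsewhere.
  On $I\times J$ we have
  \[
  M'_{sq}=(w_q-w_s)\sum_{j=0}^{\nu-1}x_s^jx_q^{-j-1},
  \]
  which is a matrix of rank at most $2\nu$. So $M'$ has rank at most
  \[
  2\nu+(k'-|I|)+(k'-|J|)\le k'-\nu.
  \]
  Expand $\det(M'+M'')$ by linearity in the rows. Of the $2^{k'}$
  determinants obtained, only those with at least $\nu$ rows from $M''$
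  can be non-zero. We have $|M''_{sq}|_v\le e^{-\nu\ell(v)}|M_{sq}|_v$.
  Also $|M'_{sq}|_v\le|M_{sq}|_v$, with an extra factor $2$ at
  archimedean places. This gives~\eqref{e:det}.

  Take logarithms in~\eqref{e:det}, multiply by $\lambda_v$ and sum. By
  the product formula and~\eqref{e:Delta},
  \begin{align*}
  \nu^2\|\ell\|&\le\log(4^kk!)
  +\sum_{q\in F'}\big\|\max_{s\in S}|\Delta_{sq}|\big\|
  +\sum_{y\in S'\cup F'}\|\langle w_y\rangle\|\\
  &\le k\log(4k)+\theta^3k^2h+2kh.
  \end{align*}
  As $k$ is large, $\|\ell\|\le2\theta h$. By~\eqref{e:shift}, the means
  of the $[a_i]_T$ and of the $[b_i]_T$ differ by at most
  $\ell+6\nu T/k'$. Replacing $S'$ by $S$ changes the first mean by
  $O(\theta T)$. This proves~\eqref{e:block}.

  Now let $F\subset B_1$ have size at least $k^3$. By Lemma~\ref{l:rank}
  and the choice of $S$, we can remove blocks from $F$ until fewer than
  $2k^2$ points remain. Averaging, we see that~\eqref{e:block} holds with
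  $F$ in place of $F'$. Since $\theta$ is small, $(x_q)_{q\in B_1}$ is
  steady.

  Finally, the matrix $(\sigma(s,q))$ is the complex conjugate of
  $(1/\sigma(s,q))$, so it is non-singular on the same blocks. Thus the
  same proof applies with $z$ and $w$ interchanged.
\end{proof}

\begin{lemma}\label{l:rigid}
  If $\mu\le\theta^4$ then $(A^*,B^*)$ is rigid.
\end{lemma}
\begin{proof}
  Take $S$ and $B_1$ from Lemma~\ref{l:steady}, and let
  $p\in A_1\setminus S$. Call $q\in B_1$ \emph{crowded} if
  $d(\sigma(p,q'),\sigma(p,q))\le\delta h_p$ for at least $k^3$ points
  $q'\in B_1$. By Lemma~\ref{l:rich}, with $a'_r=b'_r=1$ and
  $\rho=\delta$, the numbers $\sigma(p,q)$ with $q$ crowded lie in a ball
  of radius $c_1h_p$. So, by Lemma~\ref{l:draw}(ii), at least
  $(c_1-2\theta)|B_0|$ points of $B_1$ are not crowded. Choosing greedily
  among these gives a set $E_p$ of size at least $c_1|B_0|/(2k^3)$
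  satisfying (R2), and (R1) holds by Lemma~\ref{l:steady}. There are at
  least $c_1|A|/2$ choices for $p$. As $k$ is large,
  $|E|\ge|A^*||B^*|/k^4$.
\end{proof}

\section{Branching pairs}\label{s:branch}

When $\mu$ is large we find many small subpairs, each of which leaves a
trace on $\sigma(p,q)$ at some place. Since $\theta$ is now fixed,
constants may depend on it.

\begin{defn}
  A pair $(A,B)$ is \emph{branching} if there are a \emph{centre}
  $\sigma_0\in K^*$, a \emph{scale} $h\ge1$, non-negative functions
  $\rho_x$ on the places with $\|\rho_x\|\le h$ for $x\in A\cup B$, and
  finitely many labelled subpairs $(A',B')$, called \emph{children}, with
  the following properties. Each label is of the form $(v,t)$, where $v$
  is a place and $t\in2^{\Z}$.
  \begin{enumerate}
  \item[(B1)] Children with the same label have no point in common, and
    every child has $|A'||B'|\le|A||B|/\sqrt k$.
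  \item[(B2)] The sum of $\lambda_vt\,|A'||B'|$ over all children is at
    least $c_2h|A||B|$.
  \item[(B3)] If $p$ and $q$ are on opposite sides of a child with label
    $(v,t)$, then $d(\sigma(p,q),\sigma_0)\le4h$ and
    \[
    t\le4\rho_p(v)+4\big|\log|\sigma(p,q)/\sigma_0|_v\big|.
    \]
  \item[(B4)] For any two distinct points, the sum of $\lambda_vt$ over
    the children containing both, on either side, is at most $4h$.
  \end{enumerate}
  Here $c_2\in(0,1)$ is the absolute constant given by the next proof.
\end{defn}

\begin{lemma}\label{l:branch}
  If $\mu>\theta^4$ then $(A^*,B^*)$ is branching.
\end{lemma}
\begin{proof}
  The positive or the negative parts of the $\Delta_{sq}$ contribute at
  least half of $\mu$. We may suppose it is the positive parts, as
  otherwise we argue with $z$ and $w$ interchanged. We use the labels
  $(v,t)$ such that $t\ge8$ if $v$ is archimedean. Let $G_{v,t}$ be the
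  set of $(p,q)\in A_0\times B_0$ with $4t<\Delta_{pq}(v)\le8t$, and let
  $\beta_{v,t}(q)$ be the proportion of $p\in A_0$ with
  $(p,q)\in G_{v,t}$. Only finitely many $G_{v,t}$ are non-empty. We have
  \[
  \tfrac12\theta^4kh\le32+\sum_{v,t}8\lambda_vt\,
  \E_q\min(1,k\beta_{v,t}(q)).
  \]
  So, for large $k$ and with $c=\theta^4/32$,
  \begin{equation}\label{e:mass}
  \sum_{v,t}\lambda_vt\,\E_q\min(1/k,\beta_{v,t}(q))\ge ch.
  \end{equation}

  Let $\Lambda=12/c$. Delete from $G_{v,t}$ all $(p,q)$ with
  $Y_{pq}(v)>\Lambda t$. This reduces the sum in~\eqref{e:mass} by at
  most $\E\|Y_{pq}\|/\Lambda\le2h/\Lambda$. Call $q$ \emph{heavy} for
  $(v,t)$ if $\Delta_{pq}(v)\ge t$ for more than $\Lambda|A_0|/k$ points
  $p\in A_0$, and also delete all $(p,q)$ with $q$ heavy. This reduces
  the sum by at most
  \[
  \sum_{v,t}\frac{\lambda_vt}k\,\Prb(q\text{ is heavy})
  \le\frac1\Lambda\sum_{v,t}\lambda_vt\,\Prb(Y_{pq}(v)\ge t)
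  \le\frac{4h}\Lambda.
  \]
  Thus what remains satisfies
  $\sum\lambda_vt|G_{v,t}|\ge\frac12ch|A_0||B_0|$.

  Fix a label. For $(p,q)\in G_{v,t}$ let $u$ be the least integer
  multiple of $t$ exceeding $Y'_{pq}(v)$. It takes at most $\Lambda+1$
  values, and we keep only those $(p,q)$ giving the most popular one.
  They satisfy
  \begin{equation}\label{e:closefar}
  \chi_v(z_p,z_q)<e^{-u-3t}\qquad\text{and}\qquad\chi_v(w_p,w_q)>e^{-u}.
  \end{equation}
  We now partition $A_0\cup B_0$ into cells and declare some points red
  and some blue, at random, so that
  \begin{itemize}
  \item any $x,y$ in the same cell have $\chi_v(z_x,z_y)\le e^{-u-2t}$;
  \item if $x$ is red and $y$ is blue then $\chi_v(w_x,w_y)\ge e^{-u-t}$;
  \item if~\eqref{e:closefar} holds then, with probability at least
    $2^{-29}$, the points $p$ and $q$ share a cell, $p$ is red and $q$ is
    blue.
  \end{itemize}
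  If $v$ is not archimedean, the cells are given by the closed balls of
  radius $e^{-u-2t}$ for $z$, and we colour the closed balls of radius
  $e^{-u}$ for $w$ independently at random. If $v$ is archimedean we work
  in $\R^3$. The cells are given by a randomly translated grid of cubes
  of side $\frac12e^{-u-2t}$, which separates $z_p$ from $z_q$ with
  probability at most $6e^{-t}<\frac12$. We colour the cubes of a second
  grid, of side $e^{-u-t}$, independently at random. A point $x$ is blue
  if the cube containing $w_x$ is blue, and red if this cube and its $26$
  neighbours are all red. The three properties hold in both cases.

  Fix an outcome for which the event in the third property occurs for at
  least a proportion $2^{-29}$ of the remaining $(p,q)$. For each cell,
  let $A'$ be its red points in $A_0$, and let $B'$ be its blue points in
  $B_0$ that are not heavy. If both are non-empty, make $(A',B')$ a child
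  with label $(v,t)$. We keep the $\sigma_0$ and $h$ of the drawing, and
  put $\rho_x=\langle z_x\rangle$ on $A_0\cup B_0$ and $\rho_x=0$
  elsewhere.

  We have lost only constant factors, and $(A_0,B_0)$ has density
  $\theta/8$ in $(A^*,B^*)$, so (B2) holds. Points on opposite sides of a
  child have $\Delta_{pq}(v)\ge t$. As $B'$ contains a point that is not
  heavy, $|A'|\le\Lambda|A_0|/k$, and (B1) follows. Any two points of a
  child have $Y_{xy}(v)\ge t$, so the sum in (B4) is at most
  $2\|Y_{xy}\|\le4h$.

  The first part of (B3) follows from~\eqref{e:draw}. For the second we
  may suppose that $\langle z_p\rangle(v)<t/4$. The triangle inequality
  for $z_p$, $z_q$ and $\infty$ gives
  \[
  \min\big(t,\langle z_q\rangle(v)\big)\le\langle z_p\rangle(v)+t/8,
  \]
  since $\log2\le t/8$ at archimedean places. So
  $\langle z_q\rangle(v)<3t/8$, and~\eqref{e:Delta} gives
  $\log|\sigma_0/\sigma(p,q)|_v\ge3t/8$.
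\end{proof}

Lemmas~\ref{l:rigid} and~\ref{l:branch} together give the following.

\begin{proposition}\label{p:three}
  If $k$ exceeds an absolute constant, then every pair with at least
  $k^2$ points on each side is circular, rigid or branching.\qed
\end{proposition}

\section{The lower bound}\label{s:lower}

We now prove Theorem~\ref{t:main}. By adjusting $C$ we may assume that
$m$ is large. Let $k=\lceil e^{\sqrt{\log m}}\rceil$ and $L=k^b$, where
$b\ge2$ is an absolute constant chosen in Lemma~\ref{l:circular}. We pick
a starting pair with $N$ points on each side as follows.
\begin{enumerate}
\item[(a)] If some circle contains at least $m/L$ points of $P$, let
  $N=\lceil m/L\rceil$. Take one side on this circle and the other side
  off it.
\item[(b)] Otherwise let $N=\lfloor m/2\rfloor$, and take any pair.
\end{enumerate}

Call a pair \emph{small} if one side has at most $L$ points. Give every
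other pair exactly one of the types circular, rigid and branching, using
Proposition~\ref{p:three}, and fix the objects in the corresponding
definition. Now perform a random walk from the starting pair. From a
branching pair, move to a child $(A',B')$ with label $(v,t)$ with
probability proportional to $\lambda_vt|A'||B'|$. At any other pair,
stop.

Let $\Gamma$ be the sequence of labelled children visited, and let
$(A_\Gamma,B_\Gamma)$ be the final pair. Let $W(\Gamma)$ be the product
of $\lambda_vt/h$ over the steps, where $h$ is the scale of the pair
being left. By (B1) there are at most $4\log m/\log k\le4\log k$ steps,
so a constant factor lost at each step amounts to $k^{O(1)}$ in total.
Thus (B2) gives
\begin{equation}\label{e:walk}
  \Prb(\Gamma)\le k^{O(1)}\,W(\Gamma)\,|A_\Gamma||B_\Gamma|/N^2.
\end{equation}
Similarly, applying (B4) at each step gives, for distinct points $x,y$,
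\begin{equation}\label{e:two}
  \sum_{\Gamma\colon x,y\in A_\Gamma\cup B_\Gamma}W(\Gamma)\le k^{O(1)}.
\end{equation}
The implied constants here do not depend on $b$.

\begin{lemma}\label{l:circular}
  If $b$ is large enough, then the walk ends at a circular pair with
  probability at most $1/2$.
\end{lemma}
\begin{proof}
  In case (a) it never does, as a circle through three points of the
  first side misses the second. So consider case (b). If the final pair
  is circular, let $C_\Gamma$ be its circle and let
  $Q=C_\Gamma\cap(A_\Gamma\cup B_\Gamma)$. Then $|Q|\ge\theta L$ and
  $|Q|^2\ge\theta^2|A_\Gamma||B_\Gamma|$. By~\eqref{e:walk}
  and~\eqref{e:two} there is an integer $a\ge1$, independent of $b$, such
  that for all $x\ne y$
  \begin{equation}\label{e:Q}
    \sum_{\Gamma\colon x,y\in Q}\Prb(\Gamma)/|Q|^2\le k^a/N^2.
  \end{equation}

  Let $D=k^{a+1}$ and $b=a+2$, so that $|Q|\ge20D$. By the polynomial
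  partitioning theorem~\cite{GK}, there is a non-zero real polynomial of
  degree at most $D$, with zero set $Z$, such that each component of
  $\R^2\setminus Z$ contains $O(N/D^2)$ points of the starting pair.

  If $C_\Gamma\not\subset Z$, then $C_\Gamma$ has at most $2D$ points in
  $Z$ and meets at most $2D+1$ components. By the Cauchy--Schwarz
  inequality, there are then at least $|Q|^2/(5D)$ choices of distinct
  $x,y\in Q$ lying in one component. There are only $O(N^2/D^2)$ such
  choices in the whole starting pair. Summing~\eqref{e:Q} over them shows
  that this case has probability $O(k^a/D)=O(1/k)$.

  There are at most $D$ circles contained in $Z$, and each has fewer than
  $m/L$ points of $P$. Summing~\eqref{e:Q} over all $x\ne y$ lying on one
  of them shows that $C_\Gamma\subset Z$ with probability
  $O(k^aD/L^2)=O(1/k)$.
\end{proof}

From now on we condition on the final pair being small or rigid. Given
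$\Gamma$, choose two points $p$ and $q$ as follows. If the final pair is
rigid, choose $(p,q)$ uniformly from its set $E$. If it is small, choose
$q$ uniformly from a fixed side with at most $L$ points, and $p$
independently and uniformly from the other side. By~\eqref{e:walk},
\[
\Prb(\Gamma,p,q)\le k^{O(1)}W(\Gamma)/N^2.
\]
Write $\Ent$ for Shannon entropy and let $\omega=\E\log(1/W(\Gamma))$.
Then $\Ent(\Gamma,p,q)\ge2\log N+\omega-O(\log k)$, while
$\Ent(p)\le\log(2N)$. Let $(\Gamma',r)$ be a conditionally independent
copy of $(\Gamma,q)$ given $p$. It follows that
\begin{equation}\label{e:entropy}
  \Ent(\Gamma,q,\Gamma',r\mid p)\ge2\log N+2\omega-O(\log k).
\end{equation}
Put $\alpha=\sigma(p,q)/\sigma(p,r)$. The next lemma is our version of
the statement that a product nearly determines its factors.

\begin{lemma}\label{l:decode}
  We have $\Ent(\Gamma,q,\Gamma',r\mid p,\alpha)\le2\omega+O(\log k)$.
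\end{lemma}
\begin{proof}
  Think of two players, holding $(\Gamma,q)$ and $(\Gamma',r)$. Each
  announces the steps of her walk in order and then her point, after
  which she has \emph{finished}. The \emph{history} consists of $p$ and
  the announcements so far, and it will determine who speaks next. Hence,
  conditional on any history, the data of the two players are
  independent. The \emph{cost} of an announcement is its entropy given
  $\alpha$, conditional on the history. By the chain rule we must bound
  the expected total cost.

  A player who has reached a branching or rigid pair has a centre and a
  scale, namely those of the pair (for our point $p$). If she has
  finished, her centre is her own direction, $\sigma(p,q)$ or
  $\sigma(p,r)$, and her scale is $0$. In each case the centre and scale
  are determined by the history, and the distance from her direction to
  her centre is at most four times her scale. Until both have finished,
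  we use the first of the following rules that applies.

  \emph{Rule 1. An unfinished player at a small pair announces her
  point.} This costs at most $\log L=O(\log k)$.

  \emph{Rule 2. An unfinished player at a rigid pair, with scale $h$,
  announces her point if the other player's scale is at most
  $\delta h/8$.} Here $\alpha$ confines her direction to a ball of radius
  $\delta h/2$. By (R2) this determines her point, so the cost is zero.

  \emph{Rule 3. If both players are unfinished and at rigid pairs, they
  both announce their points.} Now $q$ and $r$ are independent and
  uniform on sets $E_p$ and $E'_p$. Suppose that the first player has the
  larger scale, $h$. By (R2), different choices of $(q,r)$ giving the
  same $\alpha$ differ in both coordinates. So, by (R1) and
  Lemma~\ref{l:rich} with $\rho=0$, the values of $\alpha$ that arise at
  least $k^3$ times form a set of diameter at most $\delta h$. By (R2)
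  again, for each $r$ at most one $q$ gives such a value. Thus these
  values have total probability at most $1/|E_p|$, and the cost is at
  most $\log k^3+(\log|E_p|)/|E_p|=O(\log k)$.

  \emph{Rule 4. Otherwise some player is at a branching pair. Of the
  players at branching pairs, one with the largest scale announces her
  next step.} Say this is the first player, with centre $\sigma_0$ and
  scale $h$. As Rule~2 does not apply, the second player has scale at
  most $8h/\delta$; let her centre be $\sigma_0'$. The next child
  contains $p$, so by (B1) it is determined by its label $(v,t)$. With
  all expectations conditional on the history, define functions on the
  places by
  \[
  X=\big|\log|\sigma(p,r)/\sigma_0'|\big|\qquad\text{and}\qquad
  \Theta=\rho_p+\big|\log|\alpha\sigma_0'/\sigma_0|\big|+\E X.
  \]
  Then $\Theta$ is determined by $\alpha$ and the history, and
  $\|\Theta\|=O(h)$. By (B3) we have $t\le4\Theta(v)+4X(v)$. Almost
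  surely $X$ vanishes wherever $\E X$ does. Hence $\Theta(v)>0$ and,
  reading $0/0$ as $0$,
  \[
  \frac t{\Theta(v)}\le4+4\,\frac{X(v)}{(\E X)(v)}.
  \]
  The label is independent of $X$, so $\E(t/\Theta(v))\le8$.

  For every $y>0$ we have $\sum_{t\in2^\Z}t/(1+t/y)^2\le4y$. So, for a
  small absolute constant $c>0$, the numbers
  \[
  \frac{c\lambda_vt}{h(1+t/\Theta(v))^2},
  \]
  taken over all labels with $\Theta(v)>0$, sum to at most $1$. By the
  inequalities of Gibbs and Jensen, the cost is at most
  \[
  \E\log\frac h{\lambda_vt}+2\,\E\log\Big(1+\frac t{\Theta(v)}\Big)+O(1)
  =\E\log\frac h{\lambda_vt}+O(1).
  \]

  Rules 1--3 are used at most twice in all, and Rule~4 is used
  $O(\log k)$ times. The terms $\log(h/\lambda_vt)$ add up to
  $-\log W(\Gamma)-\log W(\Gamma')$, which has expectation $2\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
  Since $\alpha$ is a function of $p$, $q$ and $r$,
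  inequality~\eqref{e:entropy} and Lemma~\ref{l:decode} give
  \[
  \Ent(\alpha\mid p)\ge2\log N-O(\log k)=2\log m-O(\sqrt{\log m}).
  \]
  So for some $p$ the ratio $\sigma(p,q)/\sigma(p,r)$ takes at least
  $m^2e^{-O(\sqrt{\log m})}$ values. Every value other than $1$ comes
  from an angle in $(0,\pi)$ with apex $p$, and each angle gives at most
  two values.
\end{proof}

\section{The upper bound}\label{s:upper}

A line or circle contains at most $2\sqrt m$ points of the square grid
with $m$ points. So Proposition~\ref{p:grid} does show that the factor
$e^{-C\sqrt{\log m}}$ cannot be replaced by a constant. The proof is
Erd\H{o}s's argument for the multiplication table.

\begin{proof}[Proof of Proposition~\ref{p:grid}]
  Let $X=2\sqrt m$. The angle $q\widehat pr$ is determined by
  $(q-p)(\bar r-\bar p)$, a product of two non-zero Gaussian integers of
  modulus at most $X$. By the Hardy--Ramanujan theorem for $\Z[i]$ (see,
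  for example,~\cite{Liu}), all but $o(X^2)$ such integers have
  $(1+o(1))\log\log X$ prime factors, counted with multiplicity. There
  are $o(X^4)$ products with an exceptional factor. Every other product
  has modulus at most $X^2$ and has $(2+o(1))\log\log X$ prime factors.
  By the same theorem there are $o(X^4)$ of these.
\end{proof}

\section{Open Problems}

Theorem~\ref{t:main} counts only the points that are off the richest line
or circle. It therefore leaves open the part of the question of Konyagin,
Passant and Rudnev in which these points are very few. In that range the
bound of~\cite{BRW} is the stronger one. The following case, raised
in~\cite{KPR}, seems the most basic.

\begin{question}
  Must $m$ points on a circle, together with one point that is neither on
  the circle nor its centre, realise $m^{2-o(1)}$ angles?
\end{question}

This is a problem of sum-product type. In view of the counterexample to
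the sum-product conjecture over the reals~\cite{BSSZ}, the answer may be
negative.

Next, there is a gap between the error factors in Theorem~\ref{t:main}
and Proposition~\ref{p:grid}. The grid is far from general position, so
the exact form of the conjecture in~\cite{Ascoli} also remains open.

\begin{question}
  Does Theorem~\ref{t:main} hold with the bound $m^2/(\log m)^{O(1)}$? Do
  $m$ points in general position always realise $\Omega(m^2)$ angles?
\end{question}

Finally, our proof depends on writing an angle as a ratio of two
directions, which is special to the plane.

\begin{question}
  Do $m$ points in $\R^3$, with no three on a line and no four on a
  circle, always realise $m^{2-o(1)}$ angles?
\end{question}

\begin{thebibliography}{99}

\bibitem{Ascoli}
R.~Ascoli, L.~Betti, J.~L. Duke, X.~Liu, W.~Milgrim, S.~J. Miller, E.~A.
Palsson, F.~Romero Acosta and S.~Velazquez Iannuzzelli.
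Distinct angles and angle chains in three dimensions. arXiv:2208.13284.

\bibitem{BBFLW}
P.~Balister, B.~Bollob\'as, Z.~F\"uredi, I.~Leader and M.~Walters.
Subtended angles. arXiv:1502.07869.

\bibitem{Beck}
J.~Beck. On the lattice property of the plane and some problems of Dirac,
Motzkin and Erd\H{o}s in combinatorial geometry.
\emph{Combinatorica}, 3:281--297, 1983.

\bibitem{BT}
B.~Beckermann and A.~Townsend. On the singular values of matrices with
displacement structure. \emph{SIAM J. Matrix Anal. Appl.},
38:1227--1248, 2017.

\bibitem{BRW}
K.~Bhowmick, O.~Roche-Newton and A.~Warren. Point sets determining few
angles are almost contained in a line or circle. arXiv:2609.15270.

\bibitem{BSSZ}
T.~F. Bloom, W.~Sawin, C.~Schildkraut and D.~Zhelezov. The sum-product
conjecture is false for real numbers. arXiv:2605.28781.

\bibitem{BG}
E.~Bombieri and W.~Gubler. \emph{Heights in Diophantine Geometry}.
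Cambridge University Press, 2006.

\bibitem{BZ}
E.~Bombieri and U.~Zannier. Algebraic points on subvarieties of
$\mathbb G_m^n$. \emph{Internat. Math. Res. Notices}, (7):333--347, 1995.

\bibitem{EP}
P.~Erd\H{o}s and G.~Purdy. Extremal problems in combinatorial geometry.
In \emph{Handbook of Combinatorics}, pages 809--874. Elsevier, 1995.

\bibitem{FKMPPW}
H.~L. Fleischmann, S.~V. Konyagin, S.~J. Miller, E.~A. Palsson,
E.~Pesikoff and C.~Wolf. Distinct angles in general position.
arXiv:2206.04367.

\bibitem{GK}
L.~Guth and N.~H. Katz. On the Erd\H{o}s distinct distances problem in
the plane. \emph{Ann. of Math. (2)}, 181:155--190, 2015.

\bibitem{KPR}
S.~V. Konyagin, J.~Passant and M.~Rudnev. On distinct angles in the
plane. arXiv:2402.15484.

\bibitem{Liu}
Y.-R. Liu. A generalization of the Tur\'an theorem and its applications.
\emph{Canad. Math. Bull.}, 47:573--588, 2004.

\bibitem{Loewner}
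K.~L\"owner. \"Uber monotone Matrixfunktionen. \emph{Math. Z.},
38:177--216, 1934.

\bibitem{OAI}
OpenAI. The weak pinned planar distance theorem. Preprint,
\texttt{github.com/openai/math}, 2026.

\bibitem{RN}
O.~Roche-Newton. A lower bound for the number of pinned angles determined
by a Cartesian product set. arXiv:2406.06206.

\bibitem{Szekely}
L.~A. Sz\'ekely. Crossing numbers and hard Erd\H{o}s problems in discrete
geometry. \emph{Combin. Probab. Comput.}, 6:353--358, 1997.

\end{thebibliography}

\end{document}
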